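\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, geometry, enumitem, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{\normalsize\textbf{ON THE ALGEBRAIC STRUCTURES OF $(\CC^*)^3$ AND OTHER COMMUTATIVE COMPLEX LIE GROUPS}}
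\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a variety biholomorphic to $\CC^n/\Lambda$, where $\Lambda$ is a discrete subgroup of rank at least $2n-3$, is a commutative algebraic group, and that this bound is optimal for every $n\geq 3$. In particular, we find all algebraic structures on $(\CC^*)^3$ and the birational types of all its K\"ahler compactifications.
\end{abstract}

\section{Introduction}

Our main theorem reads as follows.

\begin{theorem}\label{main}
\begin{enumerate}[label=(\arabic*)]
\item Let $\Lambda\subset\CC^n$ be a discrete subgroup of rank $r\geq 2n-3$. Then every variety biholomorphic to $\CC^n/\Lambda$ is isomorphic, as a variety, to a commutative algebraic group.
\item If $2\leq r\leq 2n-4$, then there are a discrete subgroup $\Lambda\subset\CC^n$ of rank $r$ and a quasi-projective variety biholomorphic to $\CC^n/\Lambda$ which is not isomorphic to any algebraic group.
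\end{enumerate}
\end{theorem}

A variety is an integral separated scheme of finite type over $\CC$, and an algebraic structure on a complex manifold $M$ is an isomorphism class of varieties biholomorphic to $M$. A noncompact manifold can have many of them. In Serre's example \cite[Chapter VI, \S 3]{Har70}, one takes the nonsplit extension
$$0\to\Ga\to E^\natural\to E\to 0$$
of an elliptic curve $E$. The surface $E^\natural$ is biholomorphic to $(\CC^*)^2$, although its regular functions are constant. The problem of finding all algebraic structures on such groups, or all their compactifications, goes back to Hirzebruch for $\CC^n$ and to Kodaira for $\CC\times\CC^*$; see the introduction of \cite{Suz79}. For $\CC\times\CC^*$ and $(\CC^*)^2$ it was solved by Simha, Ueda and Suzuki.

\begin{theorem}[\cite{Sim78, Ued79, Suz79}]\label{surfaces}
A variety biholomorphic to $\CC\times\CC^*$ is isomorphic to $\Aff^1\times\Gm$. A variety biholomorphic to $(\CC^*)^2$ is isomorphic to $\Gm^2$ or to $E^\natural$ for some elliptic curve $E$.
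\end{theorem}

Shastri \cite{Sha88} later classified the compactifications of surfaces with the same proper homotopy types. These works rest on the study of the boundary curve and on the classification of compact surfaces, and neither tool is available in higher dimension. New phenomena also occur there. For instance, Hwang and Varolin \cite{HV02} constructed a compactification of $(\CC^*)^4$ with no nonconstant meromorphic function.

Theorem~\ref{main} settles the case of $(\CC^*)^3$, which to our knowledge was open. For $P\in\Pic^0(E)$, let $P^\times$ be the complement of the zero section in $P$, and put
$$U(E,P)=P^\times\times_E E^\natural.$$

\begin{corollary}\label{three}
\begin{enumerate}[label=(\arabic*)]
\item The algebraic structures on $(\CC^*)^3$ are exactly $\Gm^3$ and the varieties $U(E,P)$. Moreover, $U(E,P)\cong U(E',P')$ if and only if there is an isomorphism $\varphi:E\to E'$ with $\varphi^*P'\cong P$.
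\item Let $X$ be a connected compact K\"ahler manifold and $D\subset X$ a closed analytic subset with $X\setminus D$ biholomorphic to $(\CC^*)^3$. Then $X$ is projective, and it is either rational or birational to $E\times\PP^2$ for an elliptic curve $E$.
\end{enumerate}
\end{corollary}

The closest earlier result in arbitrary dimension is due to Liu, Maxim and Wang.

\begin{theorem}[\cite{LMW21}]\label{lmw}
Let $U$ be a smooth quasi-projective variety which is homotopy equivalent to a torus. If the quasi-Albanese map of $U$ is proper, then $U$ is a semi-abelian variety.
\end{theorem}

The idea, which we take from their work, is to push the constant sheaf forward to the quasi-Albanese variety and to control it by its cohomology twisted with rank one local systems. However, the quasi-Albanese map is not proper even in Serre's example, where it is $E^\natural\to E$.

We therefore work with compact supports, and with coefficients of every characteristic in order to exclude multiple fibers. In this way we show in Theorem~\ref{fibers} that every fiber of the quasi-Albanese map of a homotopy torus is reduced and irreducible, with the compactly supported cohomology of an affine space. When $r\geq 2n-3$, it follows that this map is an isomorphism or an $\Aff^1$-bundle (Theorem~\ref{bundle}). The complex structure enters only in the last step, where we use entire curves with relatively compact image to identify the bundle.

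\section{Preliminaries}

\subsection{Quasi-Albanese Maps}

Let $U$ be a smooth variety and $(X,D)$ a smooth compactification with simple normal crossing boundary. The quasi-Albanese variety of $U$ is
$$G=H^0(X,\Omega_X^1(\log D))^*/H_1(U,\ZZ).$$

\begin{theorem}[\cite{Iit76, Fuj}]\label{qalb}
The group $G$ is a semi-abelian variety, that is, an algebraic extension
\begin{equation}\label{ext}
1\to\Gm^s\to G\xrightarrow{\ \pi\ } A\to 0
\end{equation}
of an abelian variety by a torus, and $A=\Alb(X)$. Integration defines a morphism $a:U\to G$ which is universal among morphisms to semi-abelian varieties and induces an isomorphism $H_1(U,\ZZ)/\mathrm{torsion}\to H_1(G,\ZZ)$.
\end{theorem}

We write $q=\dim A$. Then $b_1(U)=2q+s$, and hence
\begin{equation}\label{dimG}
\dim G=b_1(U)-q\geq \tfrac12\, b_1(U).
\end{equation}

Unless stated otherwise, line bundles and their cohomology are algebraic.

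\begin{lemma}\label{lines}
Let $G$ be a semi-abelian variety as in \eqref{ext}.
\begin{enumerate}[label=(\arabic*)]
\item The natural map $\cO(G)\otimes H^1(A,\cO_A)\to H^1(G,\cO_G)$ is an isomorphism.
\item Let $L\not\cong\cO_G$ be a line bundle with $c_1(L)=0$ in $H^2(G,\ZZ)$. Then $H^1(G,L)=0$, and $L$ has no nonzero holomorphic section.
\end{enumerate}
\end{lemma}

\begin{proof}
The morphism $\pi$ is affine and $\pi_*\cO_G=\bigoplus_{\chi\in\ZZ^s}P_\chi$, where $P_\chi\in\Pic^0(A)$ and $\pi^*P_\chi\cong\cO_G$. A nontrivial element of $\Pic^0(A)$ has no cohomology. Thus only the trivial summands contribute to $H^0$ and $H^1$, which gives (1).

Since $\pi$ is a Zariski locally trivial $\Gm^s$-bundle, $L\cong\pi^*M$ for some $M\in\Pic(A)$. This bundle is topologically trivial, so $\pi^*$ is injective on $H^2(A,\ZZ)$ and $M\in\Pic^0(A)$. As $L$ is nontrivial, every $M\otimes P_\chi$ is nontrivial. Therefore
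$$H^1(G,L)=\bigoplus_\chi H^1(A,M\otimes P_\chi)=0.$$
A holomorphic section of $L$ has a Laurent expansion along the fibers of $\pi$. Its coefficients are holomorphic sections of the bundles $M\otimes P_\chi$, so they all vanish.
\end{proof}

\subsection{Generic Vanishing for Constructible Sheaves}

Throughout this subsection, $k$ is an algebraically closed field of any characteristic. Sheaves are taken in the classical topology and are constructible for an algebraic stratification. Rank one local systems on a semi-abelian variety $G$ are parametrized by the torus $\operatorname{Hom}(\pi_1(G),k^*)$, and ``general'' refers to its Zariski topology.

\begin{theorem}[{\cite[Theorem 1.1]{BSS18}}]\label{GV}
Let $\cP$ be a perverse sheaf of $k$-vector spaces on an abelian variety $A$. For a general rank one local system $\cL$, we have $H^i(A,\cP\otimes\cL)=0$ for all $i\neq 0$.
\end{theorem}

For a subvariety $Z\subset A$, let $T_Z^*A\subset A\times H^0(A,\Omega_A^1)$ be the closure of the conormal bundle of its smooth locus, and let $\gamma_Z:T_Z^*A\to H^0(A,\Omega_A^1)$ be the projection. The source and the target have the same dimension. We put $\deg\gamma_Z=0$ if $\gamma_Z$ is not dominant. The next statement is Kashiwara's index formula on $A$.

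\begin{theorem}[\cite{FK00}; see \cite{KS90, Sch03} for arbitrary coefficients]\label{index}
Let $\cP$ be a perverse sheaf of $k$-vector spaces on an abelian variety $A$. Its characteristic cycle $\sum_Z n_Z\,T_Z^*A$ is effective, and
$$\chi(A,\cP)=\sum_Z n_Z\deg\gamma_Z.$$
If $n_Z=0$ for every $Z\neq A$, then $\cP$ is a shifted local system.
\end{theorem}

The next two statements are known for coefficients of characteristic zero, see \cite{GL96, KW15, Kra14, LMW21}. We give the proofs because we also need them in positive characteristic.

\begin{lemma}\label{simple}
Let $G$ be $\Gm$ or a simple abelian variety, and let $\cP$ be a perverse sheaf of $k$-vector spaces on $G$.
\begin{enumerate}[label=(\arabic*)]
\item For general $\cL$, we have $H^i_c(G,\cP\otimes\cL)=0$ for all $i\neq0$.
\item If $\chi_c(G,\cP)=0$, then $\cP$ is a shifted local system.
\end{enumerate}
\end{lemma}

\begin{proof}
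Suppose first that $G=\Gm$. Then $\cH^0\cP$ has finite support, $\cH^{-1}\cP$ has no nonzero section with finite support, and the other cohomology sheaves vanish. Outside a finite set $\Sigma$, we have $\cP=\mathcal V[1]$ for a local system $\mathcal V$. Since $G$ is not compact,
$$H_c^{-1}(G,\cP\otimes\cL)=H^0_c(G,\cH^{-1}\cP\otimes\cL)=0.$$
The group $H^1_c(G,\cP\otimes\cL)$ is a quotient of $H^2_c(G,\cH^{-1}\cP\otimes\cL)$, which is the space of coinvariants of $\mathcal V\otimes\cL$. It vanishes when $1$ is not an eigenvalue of the monodromy of $\mathcal V\otimes\cL$ around $0$. This proves (1). Next,
$$\chi_c(G,\cP)=\sum_{x\in\Sigma}\Big(\dim(\cH^0\cP)_x+\operatorname{rank}\mathcal V-\dim(\cH^{-1}\cP)_x\Big).$$
The stalk $(\cH^{-1}\cP)_x$ injects into the local monodromy invariants of $\mathcal V$. So each term is nonnegative, and it is zero only if $\cP$ is a shifted local system near $x$. This proves (2).

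Now let $G=A$ be a simple abelian variety. Then (1) is Theorem~\ref{GV}. For (2), by Theorem~\ref{index} it is enough to show that $\gamma_Z$ is dominant whenever $Z\neq A$. Assume it is not, and take a general point $(z,\omega)\in T^*_ZA$, so that $\omega\neq0$. The fiber of $\gamma_Z$ is projective and has positive dimension at this point. Hence it contains an irreducible projective curve $C\times\{\omega\}$ through $(z,\omega)$. Near $z$, the form $\omega$ is conormal to $Z$ at every point of $C\subset Z$, so $\omega|_C=0$. Then $\omega$ vanishes on the abelian subvariety generated by $C-C$. This subvariety is $A$, a contradiction.
\end{proof}

\begin{proposition}\label{conservative}
Let $G$ be a semi-abelian variety and $\cK\in D^b_c(G,k)$. If $R\Gamma_c(G,\cK\otimes\cL)=0$ for every rank one local system $\cL$, then $\cK=0$.
\end{proposition}

\begin{proof}
We use induction on $m=\dim G$, the case $m=0$ being clear.

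Suppose $G$ has a connected algebraic subgroup $G'$ with $0<\dim G'<m$, and let $p:G\to G/G'$ be the quotient. By the projection formula, $Rp_!(\cK\otimes\cL)$ satisfies the hypothesis on $G/G'$ for every $\cL$, so it is zero. By base change, $R\Gamma_c(g+G',\cK\otimes\cL)=0$ for all $g\in G$. Every character of $\pi_1(G')$ extends to $\pi_1(G)$, because $\pi_1(G')\to\pi_1(G)$ is injective and $k^*$ is divisible. By induction, $\cK$ vanishes on every coset of $G'$.

If there is no such subgroup, Lemma~\ref{simple} applies. For general $\cL$, the spectral sequence
$$E_2^{i,j}=H^i_c(G,{}^p\cH^j(\cK)\otimes\cL)\Longrightarrow H_c^{i+j}(G,\cK\otimes\cL)=0$$
is concentrated in the column $i=0$, so all its terms vanish. Twisting by $\cL$ does not change Euler characteristics, hence $\chi_c(G,{}^p\cH^j(\cK))=0$ for all $j$. It follows that the cohomology sheaves of $\cK$ are local systems. If $\cK\neq0$, let $j$ be maximal with $\cH^j\cK\neq0$. As $\pi_1(G)$ is abelian and $k$ is algebraically closed, we can choose $\cL$ such that $\cH^j\cK\otimes\cL$ has nonzero coinvariants. Then
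$$H_c^{j+2m}(G,\cK\otimes\cL)=H_c^{2m}(G,\cH^j\cK\otimes\cL)\neq0,$$
contrary to the hypothesis.
\end{proof}

\subsection{Bounded Entire Curves}

\begin{definition}
Let $M$ be a complex manifold. A holomorphic map $\gamma:\CC\to M$ is \emph{bounded} if its image is relatively compact. Given a holomorphic map $b:M\to A=V_A/\Lambda_A$ to a compact complex torus and a point $x\in M$, we put
$$S(b,x)=\{(b\circ\gamma)'(0)\mid \gamma:\CC\to M\text{ is bounded and }\gamma(0)=x\}\subset V_A.$$
\end{definition}

For a discrete subgroup $\Lambda$ of a complex vector space $V$, we denote its real span by $\Lambda_\RR$ and put $W=\Lambda_\RR\cap i\Lambda_\RR$. For $w\in W$, the curve $t\mapsto x+tw$ in $V/\Lambda$ is bounded, since it stays in a coset of the compact group $\Lambda_\RR/\Lambda$.

\begin{lemma}\label{constant}
If $M=V/\Lambda$, then $S(b,x)$ does not depend on $x$, for any holomorphic map $b:M\to A$.
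\end{lemma}

\begin{proof}
If $\gamma$ is bounded, its composition with $M\to V/\Lambda_\RR$ is a bounded harmonic map, hence constant. Thus both $\gamma'(0)$ and $i\gamma'(0)$ lie in $\Lambda_\RR$. This shows that $S(b,x)=db_x(W)$.

Lift $b$ to $\tilde b:V\to V_A$. There is a homomorphism $\varphi:\Lambda\to\Lambda_A$ with $\tilde b(v+\lambda)=\tilde b(v)+\varphi(\lambda)$, and we extend it $\RR$-linearly to $\Lambda_\RR$. Let $v$ be a lift of $x$. The function $u\mapsto\tilde b(v+u)-\varphi(u)$ on $\Lambda_\RR$ is $\Lambda$-periodic, hence bounded. So for $w\in W$ the entire function $t\mapsto\tilde b(v+tw)$ has at most linear growth, and it equals $\tilde b(v)+t\,db_x(w)$. Letting $t\to\infty$ along the real axis, we get $db_x(w)=\varphi(w)$. Therefore $S(b,x)=\varphi(W)$.
\end{proof}

\begin{lemma}\label{lift}
Let $G$ be a semi-abelian variety as in \eqref{ext}, with $A=V_A/\Lambda_A$. Every $u\in V_A$ has a lift $\tilde u\in\Lie G$ such that $t\mapsto g+t\tilde u$ is bounded for all $g\in G$.
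\end{lemma}

\begin{proof}
Write $G=\Lie G/\Lambda$. The subspace $\Lambda_\RR$ has real codimension $s$, so $\dim_\CC W\geq\dim A$. On the other hand, $\Lambda_\RR\cap\Lie\Gm^s=(i\RR)^s$ contains no complex line. Hence $W\to V_A$ is injective, and so it is bijective. We take $\tilde u\in W$.
\end{proof}

\section{Proof of the Main Theorems}

We begin with the fibers of the quasi-Albanese map. The following theorem has no restriction on the rank or on the dimension.

\begin{theorem}\label{fibers}
Let $U$ be a smooth variety of dimension $n$ which is homotopy equivalent to $(S^1)^r$. Let $a:U\to G$ be its quasi-Albanese map and put $d=n-\dim G=n-r+q$. Then $a$ is flat and surjective. Every fiber $F$ of $a$ over a closed point is reduced and irreducible of dimension $d$, and
\begin{equation}\label{coh}
H^{2d}_c(F,\ZZ)\cong\ZZ,\qquad H^i_c(F,\ZZ)=0\quad\text{for } i\neq 2d.
\end{equation}
\end{theorem}

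\begin{proof}
Both $U$ and $G$ are aspherical with free abelian fundamental group, so $a$ is a homotopy equivalence by Theorem~\ref{qalb}. Both are oriented manifolds, so $a^!\ZZ_G=\ZZ_U[2d]$, and adjunction gives a morphism
$$\tau:Ra_!\ZZ_U[2d]\to\ZZ_G.$$
Its cone $\cK$ is constructible, with finitely generated stalk cohomology. Let $k$ be an algebraically closed field, $\cL$ a rank one $k$-local system on $G$, and $m=\dim G$. Under Poincar\'e duality, the map
$$H_c^{2n-i}(U,a^*\cL)\to H_c^{2m-i}(G,\cL)$$
induced by $\tau$ becomes $a_*:H_i(U,a^*\cL)\to H_i(G,\cL)$, which is an isomorphism. By Proposition~\ref{conservative}, $\cK\otimes^L_\ZZ k=0$. This holds in every characteristic, so $\cK=0$. Taking stalks, we obtain \eqref{coh}. We also obtain that $R^{2d}a_!\ZZ_U$ is a constant sheaf.

If a fiber $F$ is nonempty of dimension $e$, then $H^i_c(F,\ZZ)=0$ for $i>2e$, and $H_c^{2e}(F,\ZZ)$ is free on the components of dimension $e$. So \eqref{coh} shows that every fiber is nonempty of dimension $d$ and has exactly one component of that dimension. No component of a fiber has dimension less than $d$, so the fibers are irreducible. Since $U$ and $G$ are smooth, $a$ is flat.

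It remains to show that $F=a^{-1}(g)$ is reduced. Let $x$ be a smooth point of $F_{\mathrm{red}}$. Choose holomorphic functions $z=(z_1,\dots,z_d)$ on $U$ near $x$ which restrict to coordinates on $F_{\mathrm{red}}$ centered at $x$. The germ of $\Phi=(a,z)$ at $x$ is finite, say of degree $\mu$. Take an open neighborhood $\Omega$ of $x$, and balls $B\subset G$ around $g$ and $B'\subset\CC^d$ around $0$, such that $\Phi:\Omega\to B\times B'$ is proper of degree $\mu$ and $z$ is injective on $F\cap\Omega$. Pullback by $\Phi$, followed by extension by zero, gives a map of sheaves
$$\ZZ_B=R^{2d}(\mathrm{pr}_1)_!\ZZ_{B\times B'}\to R^{2d}(a|_\Omega)_!\ZZ_\Omega\to (R^{2d}a_!\ZZ_U)|_B.$$
Let $\sigma$ be the image of $1$. For $g'\in B$, the value of $\sigma$ in $H^{2d}_c(a^{-1}(g'),\ZZ)=\ZZ$ is the degree of
$$z:a^{-1}(g')_{\mathrm{red}}\cap\Omega\to B'.$$
This degree is $1$ for $g'=g$, and it is $\mu$ for general $g'$. A section of a constant sheaf on $B$ which generates one stalk generates all of them, so $\mu=1$. Thus $\Phi$ is a local biholomorphism, and $a$ is smooth at $x$. The fiber $F$ is now a generically reduced local complete intersection, hence it is reduced.
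\end{proof}

We turn to the case $d\leq1$. For affine morphisms, the passage from integral fibers to an $\Aff^1$-bundle is a theorem of Kambayashi and Miyanishi \cite{KM78}. Here we do not know in advance that $a$ is affine, so we argue directly.

\begin{theorem}\label{bundle}
In the setting of Theorem~\ref{fibers}, the following hold.
\begin{enumerate}[label=(\arabic*)]
\item If $d=0$, then $a$ is an isomorphism.
\item If $d=1$, then $a$ is a torsor under a line bundle $L$ on $G$, and $K_U\cong a^*L^{-1}$.
\item If $r\geq 2n-3$, then $d\leq 1$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $d=0$, then $a$ is \'etale and bijective, which gives (1). By \eqref{dimG}, $d\leq n-r/2$, which gives (3).

Assume $d=1$ and fix $g\in G$. The map $a$ is smooth at the general point of $a^{-1}(g)$. So there is a connected \'etale neighborhood $B\to G$ of $g$ such that the base change $a_B:U_B\to B$ has two disjoint sections $s_0$ and $s_1$. Since $a_B$ is flat with reduced and irreducible fibers, $U_B$ is irreducible, and the prime divisors of $U_B$ which do not dominate $B$ are exactly the pullbacks of the prime divisors of $B$.

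By \eqref{coh}, a smooth fiber is isomorphic to $\Aff^1$. Hence the smooth completion of the generic fiber has genus zero and exactly one geometric point at infinity. This point is rational, so the generic fiber is the affine line over $\CC(B)$. Let $z$ be the coordinate on it with $z(s_0)=0$ and $z(s_1)=1$. On $U_B$ we have
$$\operatorname{div}(z)=s_0(B)+a_B^*\Delta$$
for some divisor $\Delta$ on $B$. If $f$ is a local equation of $\Delta$, then $z/f$ is a unit along $s_1(B)$, and it restricts there to $1/f$. So $\Delta=0$ and $z$ is regular.

The morphism $(a_B,z):U_B\to B\times\Aff^1$ is birational. It is quasi-finite, because each fiber of $a_B$ is an irreducible curve on which $z$ takes both values $0$ and $1$. By Zariski's Main Theorem, it is an open immersion. The only nonempty Zariski open subset of $\Aff^1$ with $H^1_c=0$ is $\Aff^1$, so \eqref{coh} shows that $(a_B,z)$ is an isomorphism.

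Thus $a$ is an $\Aff^1$-bundle in the \'etale topology. As the base is reduced, the transition maps lie in $\Ga\rtimes\Gm$, and torsors under this group are Zariski locally trivial. Hence $U$ is a torsor under a line bundle $L$. Finally, $T_{U/G}\cong a^*L$ and $K_G\cong\cO_G$, so $K_U\cong a^*L^{-1}$.
\end{proof}

\begin{remark}
Conversely, a torsor under a line bundle on a semi-abelian variety is homotopy equivalent to a torus. So Theorem~\ref{bundle} describes all smooth $n$-dimensional varieties which are homotopy equivalent to $(S^1)^r$ with $r\geq 2n-3$. For $r=2n-4$ the fibers need not be affine spaces: take the product of an abelian variety with Ramanujam's contractible surface \cite{Ram71}.
\end{remark}

The last ingredient of Theorem~\ref{main} identifies the bundles which are biholomorphic to a group. We identify $H^1(A,\cO_A)$ with the space of antilinear forms on $V_A$, with signs chosen so that the $\Ga$-torsor of class $\eta$ is
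$$A_\eta=(V_A\times\CC)/\{(\lambda,\eta(\lambda))\mid\lambda\in\Lambda_A\}$$
as a complex manifold. Each $A_\eta$ is a commutative algebraic group and $A_\eta\to A$ is a homomorphism, since $\operatorname{Ext}(A,\Ga)\cong H^1(A,\cO_A)$ by \cite[Chapter VII, no.~17]{Ser88}.

\begin{theorem}\label{group}
Let $U$ be a variety biholomorphic to $\CC^n/\Lambda$, where $\Lambda$ is discrete, and suppose that its quasi-Albanese variety $G$ has dimension $n-1$. Then $U\cong G\times_AA_\eta$ as a variety over $G$, for some $\eta\in H^1(A,\cO_A)$.
\end{theorem}

\begin{proof}
By Theorem~\ref{bundle}, $a:U\to G$ is a torsor under a line bundle $L$, with some class $e\in H^1(G,L)$. The bundle $a^*L\cong K_U^{-1}$ is holomorphically trivial. Since $a$ is a homotopy equivalence, $c_1(L)=0$. Suppose $L\not\cong\cO_G$. Then $e=0$ by Lemma~\ref{lines}(2), so $a$ has a section. Restricting $a^*L$ to this section, we see that $L$ is holomorphically trivial, which contradicts the same lemma. Hence $L\cong\cO_G$.

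Let $\eta_1,\dots,\eta_q$ be a basis of $H^1(A,\cO_A)$. By Lemma~\ref{lines}(1), $e=\sum_jf_j\,\pi^*\eta_j$ with $f_j\in\cO(G)$. For $g\in G$, consider the antilinear form
$$\varepsilon_g=\sum_jf_j(g)\,\eta_j$$
on $V_A$. We claim that
\begin{equation}\label{kernel}
S(\pi\circ a,x)=\ker\varepsilon_{a(x)}\qquad\text{for every }x\in U.
\end{equation}

Let $\tilde G=G\times_AV_A$, with points $(g,v)$. The class $e$ is represented analytically by the cocycle $\lambda\mapsto\varepsilon_g(\lambda)$ of $\Lambda_A$. So, as a complex manifold, $U$ is the quotient of $\tilde G\times\CC$ by the action
$$\lambda\cdot(g,v,w)=(g,\ v+\lambda,\ w+\varepsilon_g(\lambda)).$$
The function $h=w-\varepsilon_g(v)$ is invariant, and $(a,h):U\to G\times\CC$ is a homeomorphism.

Let $\gamma$ be a bounded entire curve with $\gamma(0)=x$, and lift it to $(g(t),v(t),w(t))$. By Liouville's theorem the functions $f_j(g(t))$ are constant, so $\varepsilon_{g(t)}=\varepsilon_{a(x)}$. Then
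$$h(\gamma(t))=w(t)-\varepsilon_{a(x)}(v(t))$$
is a bounded harmonic function, hence constant. Applying $\partial/\partial\bar t$, we get $\varepsilon_{a(x)}(v'(0))=0$.

Conversely, let $u\in\ker\varepsilon_{a(x)}$, let $(g,v,w)$ represent $x$, and take $\tilde u$ as in Lemma~\ref{lift}. Consider the entire curve
$$\gamma(t)=[\,g+t\tilde u,\ v+tu,\ w\,].$$
Since $a\circ\gamma$ is bounded, $\varepsilon$ is constant along it. Hence $h\circ\gamma$ is constant, and $\gamma$ is bounded. This proves \eqref{kernel}.

By \eqref{kernel} and Lemma~\ref{constant}, the subspace $\ker\varepsilon_g$ does not depend on $g$. If it is all of $V_A$, then $e=0$ and we take $\eta=0$. Otherwise it is the kernel of a fixed form $\eta\neq0$, and $e=f\,\pi^*\eta$ for a regular function $f$ without zeros. Dividing the local fiber coordinates by the unit $f$, we identify $U$ with the torsor of class $\pi^*\eta$, which is $G\times_AA_\eta$.
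\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(1) A variety $U$ biholomorphic to $\CC^n/\Lambda$ is smooth and homotopy equivalent to $(S^1)^r$. By Theorem~\ref{bundle}, either $U\cong G$ or $\dim G=n-1$. In the second case, $U\cong G\times_AA_\eta$ by Theorem~\ref{group}. This is a fiber product of commutative algebraic groups along homomorphisms, so it is a commutative algebraic group.

(2) Let $E$ be an elliptic curve and $M\in\Pic^0(E)$ a nontrivial line bundle. Let $Y$ be the total space of the pullback of $M$ to $E^\natural$. Since $E^\natural$ is Stein, this topologically trivial line bundle is holomorphically trivial. Thus $Y$ is biholomorphic to $(\CC^*)^2\times\CC$. On the other hand, $Y\to E$ is a composition of two $\Aff^1$-bundles, so $\Pic(E)\to\Pic(Y)$ is an isomorphism. It takes $M^{-1}$ to $K_Y$, hence $K_Y$ is not algebraically trivial.

Since $0\leq r-2\leq2(n-3)$, there is a product $H$ of $n-3$ factors, each an elliptic curve, $\Gm$ or $\Ga$, with $b_1(H)=r-2$. Then $Y\times H$ is quasi-projective and biholomorphic to $\CC^n/\Lambda$ with $\Lambda$ of rank $r$. Its canonical bundle restricts to $K_Y$ on $Y\times\{0\}$, so it is nontrivial. Therefore $Y\times H$ is not an algebraic group.
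\end{proof}

\begin{proof}[Proof of Corollary~\ref{three}]
(1) The variety $U(E,P)$ is a topologically trivial principal $\CC^*$-bundle over the Stein manifold $E^\natural$, so it is biholomorphic to $(\CC^*)^3$.

Conversely, let $U$ be biholomorphic to $(\CC^*)^3$. Then $2q+s=3$ and $d=q$. If $q=0$, then $U\cong\Gm^3$ by Theorem~\ref{bundle}. If $q=1$, then $A=E$ is an elliptic curve, $G=P^\times$ for some $P\in\Pic^0(E)$, and $U\cong P^\times\times_EE_\eta$ by Theorem~\ref{group}. If $\eta=0$, then $U$ contains a nonconstant bounded entire curve by Lemma~\ref{lift}, which is impossible in $(\CC^*)^3$. So $\eta\neq0$ and $E_\eta\cong E^\natural$.

The quasi-Albanese variety of $U(E,P)$ is $P^\times$. Hence an isomorphism $U(E,P)\cong U(E',P')$ induces an isomorphism of groups $P^\times\cong P'^\times$, and so an isomorphism $\varphi:E\to E'$ with $\varphi^*P'\cong P^{\pm1}$. Composing with $-1$ if necessary, we get $\varphi^*P'\cong P$. The converse is clear.

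(2) Put $U=X\setminus D$. We use the quasi-Albanese map $a:U\to G$ of a Zariski open subset of a compact K\"ahler manifold \cite[\S 4.5]{NW14}. It induces an isomorphism on $H_1(\,\cdot\,,\ZZ)$ modulo torsion. The group $G$ is an extension of $\Alb(X)$ by $(\CC^*)^s$, and $a$ extends meromorphically to a map from $X$ to the associated $(\PP^1)^s$-bundle $\bar G$ over $\Alb(X)$. As $2q+s=3$, we have $q\leq1$. So $G$ is a semi-abelian variety and $\bar G$ is projective.

Choose a modification $X'\to X$, with $X'$ smooth and isomorphic to $X$ over $U$, such that $D'=X'\setminus U$ is a divisor and $a$ extends to a holomorphic map $\bar a:X'\to\bar G$. Let $j:U\to X'$ be the inclusion. The complex $R\bar a_*j_!\ZZ_U$ is analytically constructible on $\bar G$, hence algebraically constructible by Chow's theorem. Its restriction to $G$ is $Ra_!\ZZ_U$. Therefore the first paragraph of the proof of Theorem~\ref{fibers} applies, and \eqref{coh} holds with $d=q$.

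If $q=0$, then $\bar a$ is bimeromorphic and $X$ is Moishezon. If $q=1$, then the general fiber of $\bar a$ is $\PP^1$ and meets $D'$ in one point. Thus $\bar a_*\cO_{X'}(D')$ has rank at least two. After a twist by an ample line bundle it is globally generated, and a quotient of two sections is a meromorphic function which is not constant on the general fiber. Since $\bar G$ is a projective surface, $X$ is again Moishezon.

A compact K\"ahler Moishezon manifold is projective, and $D$ is algebraic by Chow's theorem. By (1), $U$ is $\Gm^3$ or $U(E,P)$. The first is rational, and the second is birational to $E\times\PP^2$.
\end{proof}

\begin{remark}
For an algebraic structure on $(\CC^*)^n$, we always have $d=q\leq n/2$. So in every dimension, Theorems~\ref{bundle} and~\ref{group} show that the structures with $q\leq1$ are algebraic groups. For $q\geq2$, which requires $n\geq4$, we obtain only Theorem~\ref{fibers}. The examples in Theorem~\ref{main}(2) have a factor $\CC$, and we do not know whether $(\CC^*)^4$ has an algebraic structure which is not a group. The ranks $r\leq1$ in dimension $n\geq3$ are also not decided here.
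\end{remark}

\end{document}
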